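# Blow-up and regularization at prescribed times in the supercritical Fujita equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p>(n+2)/(n-2)$, a solution of $u_t-\Delta u=u^p$ may survive blow-up: its proper (minimal) continuation can become smooth again at once. To our knowledge, proper solutions which do so repeatedly were known only above the Joseph–Lundgren exponent $p_{JL}$, hence only for $n\ge 11$.

We construct such solutions for every $n\ge3$ and every supercritical $p$. Any finite or infinite sequence of times with large enough consecutive ratios is exactly the set of blow-up times of a global radial proper solution. In particular, smooth bounded data can produce infinitely many blow-ups. Any finite set of times, with no separation condition, is realized by a limit of global classical solutions, and this limit is the proper solution when $p\ge p_{JL}$.

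The proof adapts the multibump and intersection method of Mizoguchi and Souplet for the viscous Hamilton–Jacobi equation. It uses no special blow-up solution.

## 1. Introduction and main results

### 1.1. Problem

We study the Cauchy problem for the Fujita equation
$$
\begin{cases}u_t-\Delta u=u^p,& x\in\mathbb R^n,\ t>0,\\ u(x,0)=\phi(x),&x\in\mathbb R^n,\end{cases}\tag{1.1}
$$
with $n\ge3$, $p>1$ and $0\le\phi\in L^\infty(\mathbb R^n)$. It has a unique maximal classical solution, with existence time $T(\phi)$. If $T(\phi)<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T(\phi)$; see [QS1].

There is a canonical way to continue the solution. Let $u^M$ be the global solution obtained on replacing $u^p$ by $\min(u,M)^p$. The increasing limit of $u^M$ as $M\to\infty$ is the **proper solution** [BC, GV]. Blow-up is *complete* if this limit is identically infinite for $t>T(\phi)$, and *incomplete* otherwise.

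A **limit solution** is an a.e. limit of global classical solutions whose initial data converge uniformly to $\phi$ (cf. [FMP, MM2]). Continuations beyond blow-up need not be unique [FM], so a limit solution is not a priori the proper one.

Two exponents matter:
$$
p_S=\frac{n+2}{n-2},\qquad 
p_{JL}=\begin{cases}\infty,&n\le10,\\ 1+\dfrac4{n-4-2\sqrt{n-1}},&n\ge11.\end{cases}
$$
For completeness of blow-up when $p\le p_S$, see [BC, GV]. When $p>p_S$ there are peaking solutions, which are singular at a single instant [GV]; see [FMP, MM2] for general results on immediate regularization.

Can this event be repeated? For $p>p_{JL}$, Mizoguchi [Mi1, Mi2] obtained solutions with any finite number of blow-up times. Her construction rests on the type II solutions of Herrero and Velázquez [HV]. It does not transfer to $p_S<p<p_{JL}$, where radial blow-up is of type I under mild assumptions [MM1]. For all $p>p_S$, Mizoguchi and Vázquez [MV] found a proper solution with one incomplete blow-up followed by a complete one. Classical solutions whose norm has infinitely many high but finite peaks were built in [PY] and, recently, in [QS2].

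To our knowledge, three questions have remained open.

- Can a proper solution blow up incompletely more than once when $p_S<p\le p_{JL}$? This range contains all supercritical exponents in dimensions $3$ to $10$.
- Can it blow up infinitely often, for any value of $p$?
- Can the blow-up times be prescribed exactly?

We answer all three in the affirmative.

### 1.2. Results for proper solutions

Let $\mathcal T\subset(0,\infty)$ have no accumulation point in $[0,\infty)$. We say that a function $u\ge0$ **peaks exactly on** $\mathcal T$ if:

- $u$ is a classical solution of (1.1) outside $\{0\}\times\mathcal T$;
- $u$ is bounded on $\mathbb R^n\times I$ for every compact $I\subset[0,\infty)\setminus\mathcal T$;
- $\|u(t)\|_\infty\to\infty$ as $t\to T^-$, for every $T\in\mathcal T$.

Such a solution is global, blows up only at the origin, and is regularized immediately after each blow-up.

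**Theorem 1.1.** *Let $n\ge3$ and $p>p_S$. There exist $\Lambda,C_0>1$, depending only on $n,p$, with the following property. Let $0<T_1<T_2<\cdots$ be a finite or infinite sequence such that $T_{j+1}\ge\Lambda T_j$ for all $j$. Then there is a smooth, positive, bounded, radial $\phi$ whose proper solution $u$ peaks exactly on $\{T_1,T_2,\dots\}$ and satisfies*
$$u(x,t)\le C_0|x|^{-2/(p-1)}.$$
*If the sequence is finite, then $\phi(x)=O(e^{-|x|})$ as $|x|\to\infty$.*

Thus every $m\in\{1,2,\dots,\infty\}$ occurs as the exact number of blow-up times of a global proper solution.

### 1.3. Results for arbitrary finite sets of times

**Theorem 1.2.** *Let $n\ge3$, $p>p_S$, and let $\mathcal T\subset(0,\infty)$ be any nonempty finite set.*

*(i) There exist a smooth, positive, radial $\phi$ with $\phi(x)=O(e^{-|x|})$, and a limit solution of (1.1) which peaks exactly on $\mathcal T$.*

*(ii) If $p\ge p_{JL}$, then this limit solution is the proper solution.*

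**Remark 1.1 (Decay of the data).** Fast decay cannot be expected in Theorem 1.1 when the sequence is infinite. Indeed, borderline solutions with $\phi+|x||\nabla\phi|=o(|x|^{-2/(p-1)})$ are eventually regular [So, Theorem 5].

**Remark 1.2 (What is left open).** The constant $\Lambda$ comes from a compactness argument and is not explicit. For $p_S<p<p_{JL}$ and times that are close together, we do not know whether the limit solution of Theorem 1.2 is proper.

### 1.4. Differences from the viscous Hamilton–Jacobi equation

Our starting point is the work of Mizoguchi and Souplet [MS] on $u_t-\Delta u=|\nabla u|^p$. We borrow two ideas from it.

First, take data made of $m$ bumps, each crossing the singular steady state twice. Tune the bumps so that the desired singular events use up all $2m$ intersections. No other singular event can then occur. Second, count the intersections on smooth approximations, against regular steady states of large height.

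In [MS] all solutions are global and depend continuously on the data, so the critical parameters can be selected one after another. For (1.1), slightly larger data may blow up completely, and no such continuity is available after the first blow-up. We therefore choose all parameters at once, among classical solutions, and pass to the limit afterwards. We must then prove that the limit is the minimal continuation.

### 1.5. Ideas of proofs

(i) The data are a fixed multiple of the singular steady state, truncated at height $2k$ and restricted to $m$ annuli. We choose the $2m$ radii so that $t\mapsto u(0,t)$ touches the level $k$ at each of the $m$ given times. Each contact costs two intersections with the regular steady state of height $k$. The radii are found by Borsuk's theorem. Prescribing the dropping times of a zero number by a Borsuk–Ulam argument goes back to Brunovský and Fiedler [BF]. The use of sign patterns as parameters is in the spirit of the Hobby–Rice theorem [HR].

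(ii) We let $k\to\infty$. The contacts become blow-up times. Regular times are shown to be dense, so any further singular time would cost two more intersections than are available.

(iii) The limit is the proper solution if, just after each blow-up, it lies below the singular steady state near the origin. This follows from the separation of scales in Theorem 1.1, and from the ordering of steady states in Theorem 1.2(ii).

## 2. Preliminary results I: steady states and universal estimates

From now on $n\ge3$, $p>p_S$, all functions are radial and $r=|x|$. Classical solutions on $[0,T]$ are understood to be bounded. Set $\alpha=2/(p-1)$. The condition $p>p_S$ means
$$2\alpha+2<n.\tag{2.1}$$
The equation is invariant under the scaling $u\mapsto\lambda^\alpha u(\lambda x,\lambda^2t)$.

The singular steady state is $U^*=Lr^{-\alpha}$, where $L^{p-1}=\alpha(n-2-\alpha)$. Let $U_a$ be the regular steady state with $U_a(0)=a>0$. It is known (see [QS1, Section 9]) that
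$$U_a(r)=aU_1(a^{1/\alpha}r),\qquad 0<U_a\le a,\qquad \lim_{r\to\infty}r^\alpha U_a(r)=L.$$
Hence $U_a\to U^*$ locally uniformly in $(0,\infty)$ as $a\to\infty$. Moreover,
$$p\ge p_{JL}\ \Longrightarrow\ U_a<U_b\ \text{ for }a<b,\quad\text{and}\quad pL^{p-1}\le (n-2)^2/4.\tag{2.2}$$

Since large multiples of a nontrivial nonnegative function produce blow-up, we may fix $A=A(n,p)$ such that
$$A>\sup_r r^\alpha U_1(r)\qquad\text{and}\qquad T\big(Ar^{-\alpha}\chi_{(1,2)}\big)<\infty.\tag{2.3}$$
In particular $A>L$, and
$$0<U_a<\min(2k,Ar^{-\alpha})\quad\text{for }0<a\le k.\tag{2.4}$$

Let $\mathcal G$ be the set of radial global classical solutions whose bounded initial data satisfy $0\le\phi\le Ar^{-\alpha}$. This set is scale invariant.

**Proposition 2.1.** *There exist $C_0,C_1>1$, depending only on $n,p$, such that every $u\in\mathcal G$ satisfies*
$$u\le C_0r^{-\alpha},\qquad |\nabla u|\le C_1r^{-\alpha}(r^{-1}+t^{-1/2}),\tag{2.5}$$
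$$u(r,t)\le C_1u(0,t+2r^2)\quad\text{for }t\ge r^2,\tag{2.6}$$
$$\phi=0\text{ in }(R/2,2R)\ \Longrightarrow\ u(R,t)\le C_1tR^{-\alpha-2}\ \text{ for all }t>0.\tag{2.7}$$

*Proof.* The first bound is a variant of the universal estimates in [PQS2] and [PQ, Proposition 2.1]. Suppose it fails. Apply the doubling lemma [PQS1, Lemma 5.1] to $u^{1/\alpha}$ on $\{r>0,\ t\ge0\}$, with the parabolic distance to $\{r=0\}$. We obtain $u_i\in\mathcal G$ and points $(r_i,t_i)$ such that $M_i:=u_i(r_i,t_i)^{1/\alpha}>2i/r_i$ and such that
$$v_i(y,s)=M_i^{-\alpha}u_i(r_i+y/M_i,\ t_i+s/M_i^2)$$
is at most $2^\alpha$ for $|y|+|s|^{1/2}\le i$, $s\ge-\sigma_i$, where $\sigma_i=t_iM_i^2$. In this region,
$$\partial_sv_i=\partial_y^2v_i+\frac{n-1}{r_iM_i+y}\,\partial_yv_i+v_i^p,\qquad v_i(0,0)=1,\qquad v_i(y,-\sigma_i)\le Ai^{-\alpha}.$$

If $\sigma_i$ is bounded along a subsequence, compare $v_i$ on $|y|<i/2$ with $e^{K(s+\sigma_i)}\big(Ai^{-\alpha}+Ki^{-2}(1+y^2)\big)$, for a large fixed $K$. This gives $v_i(0,0)\to0$, a contradiction. If $\sigma_i\to\infty$, a subsequence converges to a positive bounded solution of $v_s=v_{yy}+v^p$ on $\mathbb R\times\mathbb R$. No such solution exists for any $p>1$ [PQS2].

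The gradient bound follows from interior estimates at scale $\min(r,\sqrt t)$.

For (2.6) we may take $r=1$. In $\{1/4<|x|<4\}$, $u$ solves a linear equation with the bounded potential $u^{p-1}$. Harnack's inequality gives $u(1,t)\le C\inf_{1/2<|x|<2}u(x,t+1)$. Since $u(\cdot,t+2)\ge e^{\Delta}u(\cdot,t+1)$, this infimum is at most $Cu(0,t+2)$.

For (2.7) we may take $R=1$. In $\{1/2<|x|<2\}$, both $u$ and $u_t-\Delta u$ are universally bounded. Hence $u\le K(r-1)^2+C_1t$ there, for suitable $K$ and $C_1$. ∎

By (2.5) and parabolic estimates, every sequence in $\mathcal G$ has a subsequence converging in $C^{2,1}_{loc}(\{r>0,\ t>0\})$. We write $u_i\to u$ for this convergence. The limit solves the equation for $r>0$ and satisfies (2.5).

## 3. Preliminary results II: criteria for regularity

Let $u_i\in\mathcal G$ and $u_i\to u$. Call $t_0>0$ **regular** if the $u_i$ are uniformly bounded on $\mathbb R^n\times I$ for some neighborhood $I$ of $t_0$, and **singular** otherwise. Near a regular time the convergence holds in $C^{2,1}_{loc}$ across $x=0$, so $u$ is a bounded classical solution there.

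This section proves three results. The first is an $\varepsilon$-regularity criterion of a familiar type (cf. [CDZ, MM1]).

**Proposition 3.1.** *If $r^\alpha u(r,t)\to0$ as $r\to0$ and $t\to t_0^-$, then $t_0$ is regular.*

**Proposition 3.2.** *If $u-U^*$ does not vanish in $(0,\rho]\times I$, for some $\rho>0$ and some open interval $I$, then every $t_0\in I$ is regular.*

The third says that a large value at time $t$ must come from data at distance about $\sqrt t$.

**Proposition 3.3.** *There exist $\delta\in(0,1)$ and $k_0>0$, depending only on $n,p$, such that for all $u\in\mathcal G$ and $t>0$,*
$$\phi=0\text{ in }(\delta\sqrt t,\ \delta^{-1}\sqrt t)\ \Longrightarrow\ u(0,t)\le k_0t^{-\alpha/2}.$$

We use the Giga–Kohn energy. For $0<t<T$ and $\tau=T-t$, with $G_\tau$ the heat kernel, set
$$\mathcal E_u(T,t)=\tau^{\alpha+1}\int_{\mathbb R^n}\Big(\frac12|\nabla u|^2+\frac{\alpha}{4\tau}u^2-\frac{u^{p+1}}{p+1}\Big)(x,t)\,G_\tau(x)\,dx .$$
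For $u\in\mathcal G$ it is known ([GK]; see also [So, Proposition 4.3]) that
$$\mathcal E_u(T,\cdot)\text{ is nonincreasing},\qquad \Big(\tau^\alpha\!\int u^2(x,t)G_\tau\,dx\Big)^{\frac{p+1}2}\le C\,\mathcal E_u(T,t).\tag{3.1}$$
By (2.1), (2.5) and dominated convergence, $\mathcal E_{u_i}(T_i,t)\to\mathcal E_u(T,t)$ whenever $u_i\to u$ and $T_i\to T>t$. In particular, (3.1) also holds for the limit.

*Proof of Proposition 3.1.* As $\lambda\to0$, the functions $\lambda^\alpha u(\lambda x,t_0+\lambda^2s)$ tend to $0$ locally uniformly in $\{r>0,\ s<0\}$, and so do their gradients. By (2.5) and dominated convergence, $\mathcal E_u(t_0,t)\to0$ as $t\to t_0^-$.

Given $\varepsilon>0$, fix $t'\in(t_0/2,t_0)$ with $\mathcal E_u(t_0,t')<\varepsilon$. There is $\rho>0$, with $2\rho^2<t_0-t'$, such that $\mathcal E_{u_i}(T,t')<\varepsilon$ for $|T-t_0|\le2\rho^2$ and all large $i$. Let $r\le\rho$ and $|t-t_0|\le\rho^2$. Then (3.1) with $T=t+r^2$ gives
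$$\int_{r<|x|<2r}u_i^2(x,t)\,dx\le C\varepsilon^{2/(p+1)}r^{n-2\alpha}.$$
Also $|\nabla u_i|\le Cr^{-\alpha-1}$ on this annulus. Fixing $\varepsilon=\varepsilon(n,p)$ small, we obtain
$$u_i\le U^*/2\quad\text{for }r\le\rho,\ |t-t_0|\le\rho^2.$$

Let $b=3L/4$ and $\mu=2(L^{p-1}-b^{p-1})/\alpha$. Choose $c\in(0,1)$ with $(1+2c\mu)^{-\alpha/2}\ge2/3$, and set
$$\bar u=b\,q^{-\alpha/2},\qquad q=r^2+\mu(t-t_0+c\rho^2).$$
Since $\Delta\bar u\le-L^{p-1}\bar u/q$, we have
$$\bar u_t-\Delta\bar u-\bar u^p\ge\big(L^{p-1}-\alpha\mu/2-b^{p-1}\big)\bar u/q=0 .$$
Moreover $\bar u\ge U^*/2$ on the parabolic boundary of $\{r<\rho,\ |t-t_0|<c\rho^2\}$. So $u_i\le\bar u$ in this cylinder. Together with (2.5), this proves the claim. ∎

*Proof of Proposition 3.2.* Let $\nu=n-2\alpha>2$ and $\mathcal L=\partial_r^2+\frac{\nu-1}r\partial_r$. The bounded function $h=u/U^*$ solves
$$h_t-\mathcal Lh=L^{p-1}r^{-2}(h^p-h).\tag{3.2}$$
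Either $h<1$ or $h>1$ throughout $(0,\rho]\times I$. In both cases $g=|h-1|$ satisfies $g_t-\mathcal Lg\ge0$ there.

Decrease $\rho$ so that $[t_0-\rho^2,t_0+\rho^2]\subset I$, and let $c>0$ be the minimum of $g(\rho,\cdot)$ on this interval. The function
$$\psi=\frac c{2\rho^2}\Big(t-t_0+\rho^2+\frac{r^2-\rho^2}{2\nu}\Big)$$
solves $\psi_t=\mathcal L\psi$. It is at most $c$ for $r=\rho$, and nonpositive for $t=t_0-\rho^2$. As $\mathcal Lr^{2-\nu}=0$ and $\nu>2$, the maximum principle gives $g+\varepsilon r^{2-\nu}\ge\psi$ for every $\varepsilon>0$. Hence
$$\liminf_{(r,t)\to(0,t_0)}|h-1|\ge\psi(0,t_0)>0.\tag{3.3}$$

Let $\sigma$ be the upper limit of $h$ at $(0,t_0)$ if $h<1$, and the lower limit if $h>1$. Take $(r_l,s_l)\to(0,t_0)$ with $h(r_l,s_l)\to\sigma$. A subsequence of $h(r_lr,\,s_l+r_l^2s)$ converges to a solution of (3.2) on $(0,\infty)\times\mathbb R$. This solution attains its maximum (respectively, its minimum) $\sigma$ at $(1,0)$.

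If $h>1$, evaluating (3.2) at this point gives $\sigma^p\le\sigma$, which contradicts (3.3). If $h<1$, it gives $\sigma^p\ge\sigma$, so $\sigma=0$ by (3.3). Proposition 3.1 now applies. ∎

*Proof of Proposition 3.3.* By scaling, take $t=1$. If the statement fails, there are $u_i\in\mathcal G$ with $\phi_i=0$ in $(1/i,i)$ and $u_i(0,1)>i$. We may assume $u_i\to u$.

By (2.7), $u\le C_1tr^{-\alpha-2}$. Interior estimates then give $|\nabla u|\le Ct^{1/2}r^{-\alpha-2}$ for $t\le r^2$. Combined with (2.5), this shows that $|\nabla u|\le Cr^{-\alpha-1}$ everywhere, and that $u$ and $\nabla u$ tend to $0$ pointwise as $t\to0$.

Thus $\mathcal E_u(T,t)\to0$ as $t\to0$, for every $T$. By (3.1), $u\equiv0$. So the time $1$ is regular by Proposition 3.1, a contradiction. ∎

## 4. Zero number properties I: contacts at the origin

Let $z_R(g)$ be the number of sign changes of $g$ on $(0,R)$. If $g$ is only piecewise continuous, its points of discontinuity are ignored. This number is lower semicontinuous under pointwise convergence.

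**Proposition 4.1.** *Let $w=u-U_a$, where $u$ is a classical solution on $[0,T]$, or let $w$ be a bounded solution of the heat equation. Assume that $w(\cdot,0)$ is piecewise continuous and continuous at $r=R$, and that $w(R,t)\ne0$ on $[0,T]$. Set $N(t)=z_R(w(\cdot,t))$ and assume $N(0)<\infty$.*

*(i) $N$ is nonincreasing. For $0\le s<t\le T$, the function $w(0,\cdot)$ has at most $N(s)-N(t)$ zeros in $(s,t]$, counted with multiplicity.*

*(ii) If $N$ is constant on an open interval, then at those times all zeros of $w(\cdot,t)$ in $[0,R]$ are simple.*

*Proof.* The function $w$ solves $w_t=\Delta w+cw$ with $c$ bounded and radial. The monotonicity of $N$ and assertion (ii) are standard [An, CP]. Monotonicity extends to $s=0$: in the linear problem, multiply $w(\cdot,0)$ by cut-offs vanishing near its discontinuities, and use lower semicontinuity.

It remains to count multiplicities. Let $w(0,t_0)=0$ with $t_0>0$. In the first case this forces $u\not\equiv0$, so $u>0$ for $t>0$. In both cases $c$ is therefore smooth for $t>0$, and $w(\cdot,t_0)$ is real analytic [Fr]. Since $w(R,t_0)\neq0$, there are $d\ge1$ and $b\ne0$ with
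$$w(x,t_0)=b|x|^{2d}+O(|x|^{2d+2}).$$
Differentiating the equation gives
$$\partial_t^lw(x,t_0)=b\,\Delta^l|x|^{2d}+O(|x|^{2d-2l+2}),\qquad 0\le l\le d.$$
So $t_0$ is a zero of $w(0,\cdot)$ of multiplicity exactly $d$. By Taylor's formula, locally uniformly in $x$,
$$\lim_{\varepsilon\to0}\varepsilon^{-2d}w(\varepsilon x,t_0-\varepsilon^2)=b\sum_{l=0}^d\frac{(-1)^l}{l!}\Delta^l|x|^{2d}=b\,(-4)^d\,d!\,L_d^{(n/2-1)}\big(|x|^2/4\big).$$
The Laguerre polynomial on the right has $d$ simple positive roots. Hence $w(\cdot,t_0-\varepsilon^2)$ changes sign at least $d$ times within distance $O(\varepsilon)$ of the origin. The $N(t_0)$ sign changes of $w(\cdot,t_0)$ persist at a fixed distance from the origin. Therefore $N(t_0-\varepsilon^2)\ge N(t_0)+d$ for small $\varepsilon$, and (i) follows. ∎

## 5. Classical solutions with prescribed peaks

For $k>0$ and $E\subset(0,\infty)$, set
$$\Phi_{k,E}=\min(2k,Ar^{-\alpha})\,\chi_E .$$
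By (2.4), for $a\le k$ the function $\Phi_{k,E}-U_a$ is positive on $E$ and negative elsewhere.

**Proposition 5.1.** *Let $0<t_1<\dots<t_m$ and $k>0$. There is a set $E$, the union of $m$ bounded open intervals with disjoint closures in $(0,\infty)$, such that the solution $u$ with data $\Phi_{k,E}$ belongs to $\mathcal G$ and has the following properties.*

*(i) $u(0,t_j)=k$ and $u_t(0,t_j)=0$ for all $j$, and $u(0,t)<k$ at all other times.*

*(ii) For $j<m$ and $t\in(t_j,t_{j+1})$, the function $u(\cdot,t)-U_k$ has exactly $2(m-j)$ zeros, all simple.*

*(iii) $E$ contains no interval $(\rho,2\rho)$ with $\rho\ge(A/2k)^{1/\alpha}$.*

*Proof.* The height $k$ serves as a homotopy parameter, with $k=0$ corresponding to the heat equation.

**Step 1.** *A $2m$-parameter family.* Let $D$ be the open unit ball of $\mathbb R^{2m}$. For $\eta\in\overline D$, set
$$P_\eta(r)=|\eta|-1+\sum_{l=1}^{2m}\eta_lr^l,\qquad E_\eta=\{r>0:\ P_\eta(r)>0\}.$$
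Since $P_\eta\not\equiv0$, the function $\chi_{E_\eta}$ depends continuously on $\eta$ for a.e. convergence.

For $k>0$, let $u_{k,\eta}$ be the solution with data $\Phi_{k,E_\eta}$, and define
$$w_{k,\eta}=(u_{k,\eta}-U_k)/k,\qquad w_{0,\eta}=e^{t\Delta}\operatorname{sgn}P_\eta .$$
Let $\mathcal O\subset[0,\infty)\times\overline D$ consist of the pairs $(k,\eta)$ with $k=0$ or $T(\Phi_{k,E_\eta})>t_m$. On $\mathcal O$, define
$$F(k,\eta)=\big(w_{k,\eta}(0,t_j),\ \partial_tw_{k,\eta}(0,t_j)\big)_{1\le j\le m}\in\mathbb R^{2m}.$$

We claim that $\mathcal O$ is relatively open and that $F$ is continuous. Near a point with $k>0$, the data are bounded in $L^\infty$ and continuous in $L^q$ for $q>n/\alpha$. So the solution at a small positive time is continuous in $L^\infty$, and the usual continuous dependence applies from then on.

Near $k=0$, the function $v=u_{k,\eta}/k$ solves $v_t-\Delta v=k^{p-1}v^p$ with data in $[0,2]$. For small $k$ it exists and is bounded by $4$ on $[0,2t_m]$. As $(k,\eta)\to(0,\eta_0)$, its data tend a.e. to $2\chi_{E_{\eta_0}}$, while $U_k/k\to1$. Hence $w_{k,\eta}\to w_{0,\eta_0}$ in $C^{2,1}_{loc}$ for $t>0$. This proves the claim.

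**Step 2.** *Structure of the zeros of $F$.* Let $F(k,\eta)=0$ and $w=w_{k,\eta}$. Fix $T\ge t_m$ within the existence interval.

For large $r$, the function $w$ has the sign of $P_\eta$, uniformly for $t\in[0,T]$. This is clear if $k=0$. If $k>0$, use $e^{t\Delta}\phi\le u\le e^{Kt}e^{t\Delta}\phi$ for some $K$. If $E_\eta$ is bounded, this gives $r^\alpha u\to0$. Otherwise it gives $\liminf r^\alpha u\ge A$. In either case we compare with $r^\alpha U_k\to L\in(0,A)$.

So Proposition 4.1 applies for all large $R$. Each $t_j$ is a zero of $w(0,\cdot)$ of multiplicity at least $2$, and $w(\cdot,0)$ has the sign of $P_\eta$. Thus
$$2m\le N(0)-N(t_m)\le N(0)\le 2m.$$
It follows that $P_\eta$ has $2m$ simple positive roots. Hence $P_\eta(0)\ne0$, that is, $|\eta|<1$ and $P_\eta(0)<0$. In particular $E_\eta$ has the required form.

It also follows that the $t_j$ are exactly double zeros of $w(0,\cdot)$, that there are no other zeros, and that $N=2(m-j)$ on $(t_j,t_{j+1})$. Since $w(0,t)<0$ for small $t$, properties (i) and (ii) hold when $k>0$.

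Finally $N(t_m)=0$ and $w<0$ for large $r$. For $k>0$ this means $u(\cdot,t_m)\le U_k$, so $u$ is global and $u\in\mathcal G$. Property (iii) then follows from (2.3), scaling and comparison.

**Step 3.** *A priori bound.* We claim that every zero of $F$ with $k>0$ satisfies
$$u_{k,\eta}\le Ck\quad\text{in }\mathbb R^n\times(0,\infty),\qquad C=C(n,p).\tag{5.1}$$
For $t\ge r^2$ this follows from (2.6) and (i). For $t\le ck^{-2/\alpha}$, with $c=c(p)$ small, comparison with the ODE gives $u\le4k$. In the remaining region $r^2>ck^{-2/\alpha}$, and (2.5) applies.

**Step 4.** *The degree.* Fix $K>0$ and let $\mathcal Z$ be the set of zeros of $F$ with $k\le K$. By (5.1) and continuous dependence, every limit point of $\mathcal Z$ lies in $\mathcal O$. So $\mathcal Z$ is compact. By Step 2, it is contained in $[0,K]\times D$.

Choose a relatively open neighborhood $\mathcal V$ of $\mathcal Z$ in $[0,K]\times D$ whose closure lies in $\mathcal O$, and let $\mathcal V_k$ be its section at $k$. By homotopy invariance and excision, the Brouwer degree satisfies
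$$\deg(F(K,\cdot),\mathcal V_K,0)=\deg(F(0,\cdot),\mathcal V_0,0)=\deg(F(0,\cdot),D,0).$$
On $\partial D$ we have $P_{-\eta}=-P_\eta$, so $F(0,\cdot)$ is odd there. By Borsuk's theorem the last degree is odd. Hence $F(K,\cdot)$ has a zero. As $K$ is arbitrary, Step 2 completes the proof. ∎

## 6. Zero number properties II: the singular times of the limit

Let $0<t_1<t_2<\cdots$ be a finite or infinite sequence. Set $m_i=m$ if it has $m$ terms, and $m_i=i$ if it is infinite. Apply Proposition 5.1 to $t_1,\dots,t_{m_i}$, with heights $k_i\to\infty$. This gives sets $E_i$, data $\phi_i$ and solutions $u_i\in\mathcal G$. Passing to a subsequence, we assume $u_i\to u$.

**Proposition 6.1.** *Let $J\ge1$, $T>t_J$ and $R>0$ satisfy $C_1T\le LR^2/2$. Assume that, for all large $i$,*
$$E_i\cap(R/2,2R)=\emptyset\quad\text{and}\quad E_i\cap(0,R)\text{ has at most }J\text{ components}.$$
*Then the singular times in $(0,T)$ are exactly $t_1,\dots,t_J$. Moreover,*
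$$u\le U^*\ \text{ in }(0,R]\times[t_J,T],\qquad u(R,t)\le U^*(R)/2\ \text{ for }0<t\le T.\tag{6.1}$$

*Proof.* **Step 1.** *Counting intersections.* By (2.7), $u_i(R,t)\le U^*(R)/2$ on $[0,T]$. Choose $a_0$ such that $U_a(R)>U^*(R)/2$ for all $a\ge a_0$. For $a_0\le a\le k_i$ we have $z_R(\phi_i-U_a)\le2J$. Proposition 4.1 then gives
$$u_i(0,\cdot)-a\ \text{ has at most $2J$ zeros in }(0,T],\tag{6.2}$$
and $z_R(u_i(\cdot,t)-U_a)\le2J$ on $[0,T]$.

Take $a=k_i$. The double zeros at $t_1,\dots,t_J$ use up all sign changes, so $u_i\le U_{k_i}$ in $(0,R]\times[t_J,T]$. Letting $i\to\infty$, we obtain (6.1) and
$$z_R(u(\cdot,t)-U^*)\le2J,\qquad0<t\le T.$$

**Step 2.** *Regular times are dense in $(0,T)$.* Let $I\subset(0,T)$ be an open interval. Choose $s\in I$ at which $z_R(u(\cdot,t)-U^*)$ attains its maximum $N$ over $I$. By (6.1), $u(\cdot,s)\not\equiv U^*$ on $(0,R)$. So there are points $0<\rho_0<\dots<\rho_N<R$ at which $u(\cdot,s)-U^*$ takes nonzero values of alternating signs. These signs persist on an open interval $I'$ with $s\in I'\subset I$.

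By the maximality of $N$, the function $u-U^*$ does not change sign in $(0,\rho_0]\times I'$. By the strong maximum principle it does not vanish there. Proposition 3.2 shows that $s$ is regular.

**Step 3.** *There is no other singular time.* Each $t_j$ is singular, since $u_i(0,t_j)=k_i\to\infty$. Suppose that $t_*\in(0,T)$ is another singular time. By Step 2, there are regular times $\tau_0<\dots<\tau_{J+1}$ in $(0,T)$ such that each interval $(\tau_{l-1},\tau_l)$ contains exactly one of $t_1,\dots,t_J,t_*$. Fix $a\ge a_0$ larger than all the numbers $u_i(0,\tau_l)$.

Let $I$ be the interval containing $t_*$. If $u_i(0,\cdot)\le a$ on $I$ for all large $i$, then (2.5) and (2.6) would make $t_*$ regular. So there are arbitrarily large $i$ for which $u_i(0,\cdot)$ exceeds $a$ somewhere in $I$. If also $k_i>a$, it exceeds $a$ in each of the $J+1$ intervals. It then takes the value $a$ at least $2J+2$ times, contradicting (6.2). ∎

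## 7. Identification of the proper solution

**Proposition 7.1.** *Let $u\le C_0r^{-\alpha}$ be a radial function with bounded initial data $\phi$ which peaks exactly on $\mathcal T$. Assume that for each $T\in\mathcal T$ there are $\rho,\varepsilon>0$ such that*
$$u\le U^*\quad\text{in }(0,\rho]\times[T,T+\varepsilon].\tag{7.1}$$
*If $p<p_{JL}$, assume also that $u(\rho,T)<U^*(\rho)$. Then $u$ is the proper solution with data $\phi$.*

*Proof.* **Step 1.** *Reduction to a linear inequality.* On bounded time intervals, $u^M-u$ is bounded above. For $r>0$ it satisfies
$$(\partial_t-\Delta)(u^M-u)\le K(u^M-u)_+,\qquad K=pM^{p-1}.$$
Hence $u^M-u\le\sigma e^{Kt}r^{2-n}$ for every $\sigma>0$. The proper solution $\underline u$ therefore satisfies $\underline u\le u$. By parabolic estimates it is classical outside $\{0\}\times\mathcal T$.

By uniqueness of bounded solutions and induction, it suffices to prove the following: if $u=\underline u$ at a time $T\in\mathcal T$, for $r>0$, then $u=\underline u$ for $t>T$ close to $T$. Shift time so that $T=0$, and decrease $\varepsilon$ so that $(0,\varepsilon]\cap\mathcal T=\emptyset$. The function $v=u-\underline u\ge0$ vanishes at $t=0$ for $r>0$, and
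$$v_t-\Delta v\le pu^{p-1}v.$$

Let $q=r^2$ if $p\ge p_{JL}$, and $q=r^2+t$ if $p<p_{JL}$. After decreasing $\varepsilon$ again, we shall find functions $V,Y>0$ and constants $K,C,c>0$, $\beta>\alpha$ such that
$$u\le Cq^{-\alpha/2}\ \text{ for }r\le\rho,\qquad pu^{p-1}\le V+K,\qquad V\le C/q,\tag{7.2}$$
$$Y_t-\Delta Y\ge VY,\qquad Y\ge cq^{-\beta/2}.\tag{7.3}$$
Granting this, let $\sigma>0$ and $g=v-\sigma e^{Kt}Y$. Since $\beta>\alpha$, we have $g<0$ where $q$ is small. Elsewhere $V$ is bounded, $g$ is bounded above, and $g_t-\Delta g\le(V+K)g$. Also $g\le0$ at $t=0$. The maximum principle gives $g\le0$, and letting $\sigma\to0$ gives $v\equiv0$.

**Step 2.** *The case $p\ge p_{JL}$.* Take $V=pL^{p-1}r^{-2}$ and $Y=r^{-(n-2)/2}$. Then (7.2) follows from (7.1) and $u\le C_0r^{-\alpha}$. Property (7.3) follows from (2.1) and (2.2).

**Step 3.** *The case $p<p_{JL}$.* We use a theorem of Souplet and Weissler [SW]. For $\theta<1$ close to $1$, there is a positive self-similar solution $W^+=t^{-\alpha/2}\psi(r/\sqrt t)$, smooth for $t>0$, with initial value $U^*/\theta$; that is, $y^\alpha\psi(y)\to L/\theta$ as $y\to\infty$. In particular
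$$cq^{-\alpha/2}\le W^+\le Cq^{-\alpha/2}.$$
The function $\theta W^+$ is a supersolution with initial value $U^*$. So the solutions $W_l$ with data $\min(U^*,l)$ are global, and they increase to a solution $W\le\theta W^+$. The initial values of $W$ and $W^+$ are smooth for $r>0$. Parabolic estimates at scale $\sqrt q$, up to $t=0$, therefore give
$$|\nabla W|+|\nabla W^+|\le Cq^{-(\alpha+1)/2}.\tag{7.4}$$

We next show that $u\le W$ for $r\le\rho$ and small $t$. Fix $l_0>U^*(\rho)$. Since $u(\rho,0)<U^*(\rho)$, there is $\varepsilon_1\in(0,\varepsilon/2)$ such that
$$u(\rho,t')<W_{l_0}(\rho,t)\quad\text{for all }t,t'\in[0,2\varepsilon_1].$$
For $s\in(0,\varepsilon_1)$, the function $u(\cdot,s)$ is bounded. By (7.1), it is at most $\min(U^*,l)$ for $r\le\rho$ when $l$ is large. The comparison principle gives $u(r,s+t)\le W_l(r,t)\le W(r,t)$ for $r\le\rho$ and $t\le\varepsilon_1$. Letting $s\to0$, we obtain the claim. Hence (7.2) holds on $(0,\varepsilon_1]$ with $V=pW^{p-1}$.

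Set $Z=W^+-W$, so that $(1-\theta)W^+\le Z\le W^+$. The function $1-\xi^p-p\xi^{p-1}(1-\xi)$ has a positive minimum on $[0,\theta]$. Therefore
$$Z_t-\Delta Z-VZ=(W^+)^p-W^p-pW^{p-1}Z\ge c\,(W^+)^p\ge c'Z/q.$$
By (7.4), $|\nabla Z|^2\le C'Z^2/q$. Let $Y=Z^{1+\gamma}$ with $\gamma=c'/C'$. Then
$$Y_t-\Delta Y\ge(1+\gamma)\Big(V+\frac{c'-\gamma C'}q\Big)Y\ge VY.$$
This is (7.3) with $\beta=(1+\gamma)\alpha$. ∎

## 8. Proofs of Theorems 1.1 and 1.2

Let $T_1<T_2<\cdots$ be the prescribed times. Set $t_j=T_j+T_1$, and let $u_i\to u$ be as in Section 6. The desired solution will be
$$\tilde u(x,t)=u(x,t+T_1),\qquad\phi=u(\cdot,T_1).$$
The shift removes the discontinuities of the data.

**Lemma 8.1.** *If the singular times are exactly the $t_j$, then $\phi$ is smooth, positive and bounded, and $\tilde u$ is a limit solution which peaks exactly on $\{T_1,T_2,\dots\}$.*

*Proof.* The first two peaking properties follow from (2.5) and the definition of regular times. By Proposition 3.1, $u$ is unbounded in every left neighborhood of $t_j$. The local existence theory then gives $\|u(t)\|_\infty\to\infty$ as $t\to t_j^-$.

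The time $T_1<t_1$ is regular. So $\phi$ is smooth and bounded, and by (2.5), $u_i(\cdot,T_1)\to\phi$ uniformly. Finally $\phi\not\equiv0$, since $\tilde u$ blows up. Hence $\phi>0$ by the strong maximum principle. ∎

*Proof of Theorem 1.2(i).* Here each $E_i$ has $m$ components $(a_{i,j},b_{i,j})$. By Proposition 5.1(iii),
$$b_{i,j}\le2\max\big(a_{i,j},(A/2k_i)^{1/\alpha}\big).$$
Along a subsequence, for each $j$, the sequence $a_{i,j}$ is either bounded or tends to infinity. So there is $R_*$ such that, for each $R\ge R_*$, we have $E_i\cap(R/2,2R)=\emptyset$ for all large $i$.

Given any $T>t_m$, Proposition 6.1 applies with $J=m$ and $R$ large. Hence the singular times are exactly $t_1,\dots,t_m$, and Lemma 8.1 applies.

It remains to check the decay of $\phi$. By (2.7), $u\le C_1tr^{-\alpha-2}$ for $r\ge R_*$. In this region $u$ is bounded, vanishes at $t=0$, and satisfies $u_t-\Delta u\le Ku$ for some $K$. Comparison with $Ce^{(K+1)t-r}$ gives $\phi=O(e^{-r})$. ∎

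*Proof of Theorem 1.2(ii).* By Proposition 7.1, it suffices to verify (7.1) for $u$ at each $t_j$. For $j=m$ this is (6.1).

Let $j<m$. By Proposition 5.1(i)–(ii), the first zero $\varrho_i(t)$ of $u_i(\cdot,t)-U_{k_i}$ is a continuous function on $(t_j,t_{j+1})$, and $u_i<U_{k_i}$ for $r<\varrho_i(t)$. We show that $\varrho_i$ stays away from $0$.

Fix $t_j<s'<s<t_{j+1}$. Since $s$ is regular, $a=1+\sup_iu_i(0,s)$ is finite. For $k_i>a$, set
$$v_i=(U_a-u_i)_+\,\chi_{\{r<\varrho_i(t)\}}.$$
On the curve $r=\varrho_i(t)$ we have $u_i=U_{k_i}>U_a$, by (2.2). So $v_i$ vanishes near this curve, and
$$\partial_tv_i-\Delta v_i\le pa^{p-1}v_i$$
weakly in $\mathbb R^n\times(t_j,t_{j+1})$. Since $v_i\le a$, for every $t\in(t_j,s')$ we obtain
$$1\le v_i(0,s)\le e^{pa^{p-1}s}\big(4\pi(s-s')\big)^{-n/2}\,a\,|B_1|\,\varrho_i(t)^n .$$
Thus $\varrho_i(t)\ge\rho$ for some $\rho>0$ independent of $i$ and $t$. Consequently $u_i\le U_{k_i}$ in $(0,\rho]\times[t_j,s']$. Letting $i\to\infty$ gives (7.1). ∎

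*Proof of Theorem 1.1.* Let $\delta$ and $k_0$ be given by Proposition 3.3, and set
$$K=\max\big(4/\delta,\ 2(C_1/L)^{1/2}\big),\qquad\Lambda=2(4K/\delta)^2.$$
Then $t_{j+1}/t_j\ge\Lambda/2=(4K/\delta)^2$. Define
$$I_j=\Big(\tfrac12\delta\sqrt{t_j},\ 2\delta^{-1}\sqrt{t_j}\Big),\qquad R_j=K\sqrt{t_j}.$$
The interval $(R_j/2,2R_j)$ lies to the right of $I_j$ and to the left of $I_{j+1}$. In particular the $I_j$ are disjoint.

**Step 1.** *Location of the bumps.* Take $i$ so large that
$$k_i>k_0t_1^{-\alpha/2}\quad\text{and}\quad(A/2k_i)^{1/\alpha}\le\tfrac12\delta\sqrt{t_1}.$$
Let $j\le m_i$. Since $u_i(0,t_j)=k_i$, Proposition 3.3 shows that $E_i$ contains a point $\rho\in(\delta\sqrt{t_j},\delta^{-1}\sqrt{t_j})$. By Proposition 5.1(iii), the component of $E_i$ through $\rho$ contains neither $(\rho/2,\rho)$ nor $(\rho,2\rho)$. It is therefore contained in $I_j$.

As $E_i$ has exactly $m_i$ components, there is one in each of $I_1,\dots,I_{m_i}$, and there are no others.

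**Step 2.** *Conclusion.* For each $j$ we have $2C_1t_j\le LR_j^2/2$. By Step 1, Proposition 6.1 applies with $J=j$, $T=2t_j$ and $R=R_j$.

If the sequence is infinite, this shows that the singular times are exactly the $t_j$. If it is finite, the same conclusion and the decay of $\phi$ were obtained in the proof of Theorem 1.2(i). By Lemma 8.1, $\tilde u$ peaks exactly on $\{T_1,T_2,\dots\}$, and $\tilde u\le C_0r^{-\alpha}$ by (2.5).

Finally, (6.1) gives
$$u\le U^*\ \text{ in }(0,R_j]\times[t_j,2t_j],\qquad u(R_j,t_j)\le U^*(R_j)/2 .$$
These are the hypotheses of Proposition 7.1. Hence $\tilde u$ is the proper solution with data $\phi$. ∎
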